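\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{pro}{Proposition}
\newtheorem{theo}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[pro]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tr}{\mathrm{tr}}

\title{An exactly solvable speculative bubble\\ and the value of Shepp's constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a bubble fed by agents who follow the sign of the price variation over a fixed window. Its lifetime is a first-passage time of the Slepian process $B_{t+1}-B_t$, whose tail behaviour was left open by Shepp in 1971. We determine this tail at every level, with explicit formulas for the persistence rate and for the constant in front. At level zero the rate is the first positive root, $1.5972\ldots$, of $\sum_{k\ge0}\zeta(3/2-k)w^k/k!$. We also find the whole spectrum of the killed process, and we show that the price sampled along a long bubble is a determinantal point process. Finally, the same method gives the exact asymptotics of the Poisson scan statistic.
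\end{abstract}

{\small
\noindent\textbf{Keywords:} Speculative bubble; Persistence rate; Slepian process; Fredholm minor; Scan statistic.

\smallskip
\noindent\textbf{MSC2020:} 60G15, 60G40, 60G55, 60J70, 47B35.}

\section{Introduction}

A bubble goes on as long as investors, looking at the recent past, believe that the price is rising. Its lifetime is thus a first-passage time for a process with memory, and such times can seldom be computed. This paper presents a model where the tail of the lifetime is explicit. Its solution settles an old question on Gaussian processes.

Our starting point is the work of Gadat, Miclo and Panloup \cite{GMP}. Each of their agents measures the slope of the price over some window. When the windows follow a suitable gamma law, the price is a coordinate of a planar Gaussian diffusion, and they bound its persistence rate by multiples of its turning frequency. They ask for the exact rate, for convergence to it from a fixed initial state, and whether the quasi-stationary distribution is unique. They also suggest looking at other laws for the windows. We do not compute the rate of their diffusion. We take a single window, so that the memory no longer reduces to finitely many coordinates, and we let the agents react to the sign of the slope. For this model we answer all three questions.

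The first question belongs to a programme going back to Rice and Slepian \cite{Sl62}: find the rate of decay of the probability that a stationary Gaussian process stays on one side of a level. The rate exists under mild spectral conditions \cite{FFM}, but few values are known outside the Markov case \cite{AS}. The best-known examples, both at level zero, come from integrated Brownian motion \cite{McK} and from the covariance $1/\cosh(t/2)$ \cite{PS,FTZ,DC}.

Our model leads to the Slepian process $B_{t+1}-B_t$, whose covariance is $(1-|t|)_+$. Slepian \cite{Sl61} found the law of its maximum on $[0,T]$ for $T\le1$. Shepp \cite{Sh} expressed this law for every $T$ as an integral of a determinant, in a dimension growing with $T$, and left open its behaviour for large $T$. The rate of decay is now called Shepp's constant. Molchan \cite{Mo} bounded it at level zero, and Noonan and Zhigljavsky \cite{NZ} approximated it numerically; see also \cite{PT}. To our knowledge, its exact value was not known at any level.

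\subsection{Modeling of a trend}

Fix a window $r>0$, a buying pressure $\kappa>0$ and a volatility $c>0$. Given a continuous history on $[-r,0]$, let the price solve
\[
dX_t=\kappa\,\mathrm{sgn}(X_t-X_{t-r})\,dt+c\,dB_t,\qquad t\ge0 .
\]
There is a unique weak solution, by Girsanov's theorem. Fix $\beta\ge0$, and say that the bubble lasts as long as the slope $(X_t-X_{t-r})/r$ exceeds $\beta$. During this time $X$ is a Brownian motion with drift. Put
\[
W_t=\frac{X_{r(t-1)}-X_{-r}-\beta rt}{c\sqrt r},\qquad h=\frac{(\kappa-\beta)\sqrt r}{c}.
\]
In these units the bubble ends at
\[
\tau=\inf\{t\ge0: W_{t+1}\le W_t\}.
\]
What happens afterwards is irrelevant. So, under $\PP_f$, we let $W$ coincide on $[0,1]$ with a continuous function $f$ vanishing at $0$, and then evolve as a Brownian motion with drift $h\in\RR$.

The window process $Z_t=(W_{t+s}-W_t)_{s\in[0,1]}$ is Markovian. The law $\WW_h$ of Brownian motion with drift $h$ on $[0,1]$ is invariant for it, and $\tau$ is its exit time from $D=\{f:f(1)>0\}$. We write
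\[
Q_tg(f)=\EE_f[g(Z_t)\un_{\tau>t}].
\]
Starting from $\WW_h$ and changing the sign of $B$, we get Shepp's probability:
\[
F_h(T):=\PP_{\WW_h}[\tau>T]=\PP\Big[\max_{0\le t\le T}(B_{t+1}-B_t)<h\Big].
\]

\subsection{Results}

We begin with a qualitative statement. Its proof is a standard Perron--Frobenius argument, as in \cite{GMP,AMZ}, and is given in the appendix.

\begin{pro}\label{qsd}
For every $h\in\RR$ there are a number $\Lambda(h)$, a bounded function $\varphi>0$ on $D$, a probability $\nu$ on $D$ with $\nu(\varphi)=1$, and constants $c_0,\delta>0$ such that
\[
\big|e^{\Lambda(h)t}Q_tg(f)-\varphi(f)\nu(g)\big|\le c_0e^{-\delta t}
\]
for all $t\ge0$, $f\in D$ and measurable $g$ with $|g|\le1$. In particular $\nu$ is the only quasi-stationary distribution, and with $C(h)=\int_D\varphi\,d\WW_h$,
\[
F_h(T)=C(h)\,e^{-\Lambda(h)T}\big(1+O(e^{-\delta T})\big).
\]
\end{pro}

Thus $\Lambda(h)$ is Shepp's constant, and $\Lambda(h)/r$ is the persistence rate of the bubble, whatever its initial state in $D$. To compute it, define for real $w$
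\begin{equation}\label{Phi}
\Phi(w)=\sqrt{(-2w)_+}-\frac1{2\pi}\int_\RR\ln\big|1-e^{w-s^2/2}\big|\,ds .
\end{equation}
This function is real analytic on $\RR$ (Lemma \ref{anal}). In terms of the Riemann zeta function,
\begin{equation}\label{zeta}
\Phi(w)=\frac1{\sqrt{2\pi}}\sum_{k\ge0}\zeta\Big(\frac32-k\Big)\frac{w^k}{k!},\qquad |w|<2\pi .
\end{equation}
Since $\Phi'(u)^2=-1/(2u)+O(e^u)$ as $u\to-\infty$, we may also define
\begin{equation}\label{A}
A(w)=\lim_{v\to-\infty}\frac1{\sqrt{-2v}}\exp\Big(\int_v^w\Phi'(u)^2\,du\Big).
\end{equation}

\begin{theo}\label{T1}
The function $\Phi$ is a bijection of $\RR$ with $\Phi'<0$. For every $h\in\RR$, if $w$ is the solution of $\Phi(w)=h$, then
\[
\Lambda(h)=\frac{h^2}2+w,\qquad\qquad C(h)=\frac{A(w)}{|\Phi'(w)|}\,e^{-\Lambda(h)} .
\]
\end{theo}

The same function, continued to its other sheets, gives all the Dirichlet eigenvalues. With principal branches, put
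\[
\ell(w)=-\frac1{2\pi}\int_\RR\ln\big(1-e^{w-s^2/2}\big)ds=\frac{\mathrm{Li}_{3/2}(e^w)}{\sqrt{2\pi}},\qquad \xi_m(w)=\sqrt{4\pi im-2w}\quad(m\in\ZZ).
\]
These functions are holomorphic for $0<\Im w<2\pi$, and we extend them to $\Im w=0$ by continuity. For finite sets $I,J\subset\ZZ$ with $|I|=|J|+1$, let
\[
\Phi_{I,J}=\ell+\sum_{m\in I}\xi_m+\sum_{m\in J}\xi_m .
\]
On the real axis, $\Phi_{\{0\},\emptyset}=\Phi$.

\begin{theo}\label{T2}
The nonzero eigenvalues of the compact operator $Q_1$ on $L^2(D,\WW_h)$ are exactly the numbers $e^{-h^2/2-w}$ such that $0\le\Im w<2\pi$ and $\Phi_{I,J}(w)=h$ for some pair $(I,J)$.
\end{theo}

Next we describe the price in the middle of a long bubble. Given $\tau>n$, the law of $(W_{m+t}-W_m)_{t\ge0}$ has a limit $\PP^*$ when the integers $m$ and $n-m$ tend to infinity (see Section \ref{long}). With $w$ as in Theorem \ref{T1}, set
\begin{equation}\label{kernel}
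\cK(x)=\frac1{2\pi}\int_\Gamma\frac{e^{isx}}{1-e^{s^2/2-w}}\,ds .
\end{equation}
Here $\Gamma=\{t+i\pi/(\epsilon+|t|):t\in\RR\}$ is oriented from left to right, and $\epsilon>0$ is any number with $\pi^2/(2\epsilon^2)>-w$.

\begin{theo}\label{T3}
Let $k\ge1$, and let $g$ be a bounded measurable function with bounded support on $\{0<x_1<\dots<x_k\}$. With the convention $x_0=0$,
\[
\EE^*\Big[\sum_{0<i_1<\dots<i_k}g(W_{i_1},\dots,W_{i_k})\Big]=\frac1{|\Phi'(w)|}\int g(x)\det\big[\cK(x_j-x_i)\big]_{0\le i,j\le k}\,dx .
\]
\end{theo}

In words, the prices read once per window form a determinantal process with kernel $\cK$, seen from one of its points.

Our last result replaces Brownian motion by a Poisson process $N$ of intensity $\mu$. For an integer $k\ge1$, let
\[
F_{k,\mu}(T)=\PP[N_{t+1}-N_t\le k\ \text{ for all }t\in[0,T]].
\]
This is the distribution function of the classical scan statistic \cite{GNW}. Its exact expressions \cite{HN} are sums of determinants whose size grows with $T$, so approximations such as \cite{Na} are used in practice. We know of no earlier closed form for the rate of decay, apart from the hard-rod case $k=1$.

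Let $\mathcal T(x)=\sum_{n\ge1}n^{n-1}x^n/n!$ be the principal inverse of $u\mapsto ue^{-u}$, continued to $\mathbb C\setminus[1/e,\infty)$. Put $K=k+1$, and for $v>0$,
\[
u_j=\mathcal T\big(ve^{2\pi ij/K}\big)\quad(1\le j\le k),\qquad V=\sum_{j=1}^ku_j\in\RR .
\]

\begin{theo}\label{T4}
The map $v\mapsto Kve^{-V}$ is an increasing bijection of $(0,\infty)$. Choose $v$ so that $Kve^{-V}=\mu$. Then, for some $\delta>0$,
\[
F_{k,\mu}(T)=\frac{e^{-KV}\prod_{j\ne l}(1-u_l/u_j)}{K^{k-1}\big(K-\sum_j\frac1{1-u_j}\big)\prod_j(1-u_j)}\;e^{-(\mu+KV)(T+1)}\big(1+O(e^{-\delta T})\big).
\]
\end{theo}

\begin{rem}
The use of non-colliding paths is due to Shepp \cite{Sh} in the Brownian case; for the Poisson case see \cite{HN}. The new observation is that Shepp's integrals are the Taylor coefficients of a single Fredholm minor, that of a convolution operator on an interval, evaluated at the two endpoints. When $h$ is large this minor can be analysed by the method of Kac \cite{Kac}. Analyticity in $h$ then carries the result to all levels. The functions $\ell$, $\xi_m$ and $\int(\ell')^2$ also occur for the exclusion process on a ring \cite{DL,BL,Pr}, although we use no result from that theory.
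\end{rem}

Section \ref{prelim} introduces the Fredholm minor and the Gaussian estimates. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{eig}, Theorem \ref{T3} in Section \ref{long}, and Theorem \ref{T4} in Section \ref{scan}. Section \ref{num} gives some numerical values.

\section{Preliminaries and simplifications}\label{prelim}

We write $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/(2t)}$ and $p=p_1$. After one unit of time the window is entirely renewed. Hence $Q_1$ has, with respect to $\WW_h$, the kernel
\begin{equation}\label{q}
q(f_1,f_2)=\un\{f_1(1)+f_2(s)>f_1(s)\ \text{ for all }s\in[0,1]\}.
\end{equation}
It vanishes unless both $f_1$ and $f_2$ are in $D$.

\subsection{Reduction to a Fredholm minor}

Fix $w<0$ and put $z=e^w$. Let $P_L$ be the operator on $L^2(0,L)$ with kernel $p(y-x)$, whose norm is at most $1$. Denote by $p_L^{(n)}$ the continuous kernel of $P_L^n$, and set
\[
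\Delta_L=\det(I-zP_L),\qquad R_L(x,y)=\sum_{n\ge1}z^np_L^{(n)}(x,y)\quad (x,y\in[0,L]).
\]
For a kernel $R$ and two lists $X,X'$ of the same length, write $R\binom{X}{X'}=\det[R(x_i,x'_j)]$. For lists of length $k$, the classical formula for Fredholm minors \cite{Hu} reads
\begin{equation}\label{minor}
z^k\sum_{m\ge0}\frac{(-z)^m}{m!}\int_{[0,L]^m}p\binom{X,\,Y}{X',\,Y}\,dY=\Delta_L\,R_L\binom{X}{X'} .
\end{equation}

\begin{lem}\label{gen}
For $w<0$ and $h\in\RR$, we have in $[0,\infty]$
\[
\cG(w,h):=\sum_{n\ge1}e^{n(w+h^2/2)}F_h(n-1)=\int_0^\infty e^{hL}\,\Delta_LR_L(0,L)\,dL .
\]
\end{lem}

\begin{proof}
Start from $\WW_h$, and put $y_i=W_i$ and $L=y_n$. The event $\{\tau>n-1\}$ says that $0=y_0<y_1<\dots<y_n$ and that the $n$ paths $(W_{i-1+s})_{s\in[0,1]}$, $1\le i\le n$, never meet. The vector $(y_1,\dots,y_n)$ has density $e^{hL-nh^2/2}\prod_ip(y_i-y_{i-1})$, and given this vector the paths are independent Brownian bridges. By the Karlin--McGregor theorem \cite{KM}, its density on $\{\tau>n-1\}$ is
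\begin{equation}\label{shepp}
e^{hL-nh^2/2}\det[p(y_j-y_{i-1})]_{1\le i,j\le n}=e^{hL-nh^2/2}(-1)^{n-1}\,p\binom{0,\,Y}{L,\,Y},
\end{equation}
where $Y=(y_1,\dots,y_{n-1})$. The left-hand side is Shepp's formula, and the right-hand side is obtained by moving the last column to the front. The latter is symmetric in $Y$, so its integral over ordered points is $1/(n-1)!$ times its integral over $[0,L]^{n-1}$. Multiply by $e^{n(w+h^2/2)}$, sum these nonnegative terms, and apply \eqref{minor} with $k=1$.
\end{proof}

\subsection{Gaussian computations}

\begin{lem}\label{anal}
The function $\Phi$ extends holomorphically to $|\Im w|<2\pi$ and satisfies \eqref{zeta}.
\end{lem}

\begin{proof}
The function $\ell(w)+\sqrt{-2w}$ is holomorphic in this strip slit along $[0,\infty)$, and it equals $\Phi$ for $w<0$. Both terms are continuous up to each side of the slit. At $w\pm i0$ their imaginary parts are $\pm\sqrt{2w}$ and $\mp\sqrt{2w}$. So the two boundary values equal \eqref{Phi}, and Morera's theorem applies. Formula \eqref{zeta} follows from the classical expansion \cite[(25.12.12)]{DLMF}
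\[
\mathrm{Li}_{3/2}(e^w)=-2\sqrt{-\pi w}+\sum_{k\ge0}\zeta(3/2-k)\,w^k/k!. \qedhere
\]
\end{proof}

In the rest of this section $w<0$ and $\xi=\sqrt{-2w}$. Thus
\[
\ell(w)=\sum_{n\ge1}\frac{z^n}np_n(0),\qquad\Phi(w)=\xi+\ell(w),\qquad\Phi'(w)=\ell'(w)-\frac1\xi .
\]
The next lemma is a case of Kac's theorem \cite{Kac}, and we recall his proof.

\begin{lem}\label{kac}
As $L\to\infty$, $e^{L\ell(w)}\Delta_L$ increases to $\exp\int_{-\infty}^w\ell'(u)^2du$.
\end{lem}

\begin{proof}
Let $H_n$ be the range of the standard Gaussian random walk conditioned to be at $0$ at time $n$. Then $\tr P_L^n=p_n(0)\EE[(L-H_n)_+]$. Since $\ln\Delta_L=-\sum_nz^n\tr P_L^n/n$, we get
\[
L\ell(w)+\ln\Delta_L=\sum_{n\ge1}\frac{z^n}np_n(0)\,\EE[H_n\wedge L].
\]
For partial sums $\Sigma_j$ of exchangeable variables, $\EE[\max_{0\le j\le n}\Sigma_j]=\sum_{j=1}^n\EE[\Sigma_j^+]/j$ (see \cite{Kac}). For our bridge, $\EE[\Sigma_j^+]=\sqrt{j(n-j)/(2\pi n)}$. Pairing $j$ with $n-j$ gives
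\[
p_n(0)\EE[H_n]=\frac1{\pi n}\sum_{j=1}^{n-1}\sqrt{\frac{n-j}j}=\sum_{j=1}^{n-1}p_j(0)p_{n-j}(0).
\]
This is the coefficient of $z^n$ in $\ell'(w)^2$, and monotone convergence concludes.
\end{proof}

Now let $(\Sigma_n)$ be the random walk with steps $\mathcal N(\xi,1)$. Its renewal density is
\[
U(x)=\sum_{n\ge1}p_n(x-n\xi).
\]
By the renewal theorem \cite[Chapter XI]{Fe}, $U$ is bounded, and it tends to $1/\xi$ at $+\infty$ and to $0$ at $-\infty$. By the formula of Sparre Andersen and Spitzer \cite[Chapter XII]{Fe},
\begin{equation}\label{gamma}
\gamma:=\PP_0[\Sigma_n>0\text{ for all }n\ge1]=\exp\Big(-\sum_{n\ge1}\frac1n\int_{\xi\sqrt n}^\infty p(x)\,dx\Big).
\end{equation}
Since $ze^{\xi x}p(x)=p(x-\xi)$, the kernel
\[
U_L(x,y):=e^{\xi(y-x)}R_L(x,y)
\]
is the renewal density of this walk killed when it leaves $(0,L)$. In particular $0\le U_L\le\sup U$.

\begin{lem}\label{green}
We have $U_L(0,L)\to\gamma^2/\xi$ as $L\to\infty$. If $x\to\infty$ and $L-x\to\infty$ while $y-x$ stays fixed, then
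\[
U_L(x,y)\to U(y-x),\qquad U_L(0,x)\to\gamma/\xi,\qquad U_L(x,L)\to\gamma/\xi .
\]
\end{lem}

\begin{proof}
Let $\eta$ be the first $n\ge1$ with $\Sigma_n\notin(0,L)$. By the Markov property,
\[
U_L(x,y)=U(y-x)-\EE_x[U(y-\Sigma_\eta)].
\]
Exits above $L$ contribute $o(1)$ when $L-y\to\infty$, and exits below $0$ contribute their probability times $1/\xi+o(1)$ when $y\to\infty$. That probability tends to $0$ for a starting point going to infinity, and to $1-\gamma$ for the starting point $0$. This gives the limits of $U_L(x,y)$ and $U_L(0,x)$. Reversing the order of the steps gives $U_L(x,L)=U_L(0,L-x)$.

The same argument shows that $U^+(x)\to\gamma/\xi$, where $U^+$ is the renewal density of the walk started at $0$ and killed only below $0$. By reversal, $U^+(L-x)$ is the renewal density at $L$ of the walk started at $x<L$ and killed only above $L$. Hence
\[
U_L(0,L)=U^+(L)-\EE_0\big[U^+(L-\Sigma_\eta)\un_{\Sigma_\eta\le0}\big]\longrightarrow\frac\gamma\xi-(1-\gamma)\frac\gamma\xi=\frac{\gamma^2}\xi .\qedhere
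\]
\end{proof}

\begin{lem}\label{amp}
For $w<0$, the function $L\mapsto e^{L\Phi(w)}\Delta_LR_L(0,L)$ is bounded and tends to
\[
\frac{\gamma^2}\xi\exp\int_{-\infty}^w\ell'(u)^2du=A(w).
\]
\end{lem}

\begin{proof}
By the two previous lemmas, only the last equality needs a proof. We have $d\xi/dw=-1/\xi$, and \eqref{gamma} gives $d\ln\gamma/d\xi=\ell'(w)$. So the logarithmic derivative in $w$ of the left-hand side is
\[
\ell'(w)^2-\frac{2\ell'(w)}\xi+\frac1{\xi^2}=\Phi'(w)^2 .
\]
Moreover the left-hand side is equivalent to $1/\xi$ as $w\to-\infty$. These two properties characterize \eqref{A}.
\end{proof}

\section{Dirichlet eigenvalues}\label{eig}

\subsection{The persistence rate}\label{rate}

By Lemma \ref{pert} in the appendix, $\Lambda$ and $C$ are real analytic, and the estimate of $F_h(n)$ in Proposition \ref{qsd} is locally uniform in $h$. Put $\chi(h)=\Lambda(h)-h^2/2$.

\begin{proof}[Proof of Theorem \ref{T1}]
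Fix $w<0$ and let $h_0=\Phi(w)$. Lemmas \ref{gen} and \ref{amp} show that $\cG(w,h)$ is finite exactly when $h<h_0$, and that
\begin{equation}\label{pole1}
(h_0-h)\,\cG(w,h)\longrightarrow A(w)\qquad(h\uparrow h_0).
\end{equation}
On the other hand, by Proposition \ref{qsd}, $\cG(w,h)$ is finite exactly when $\chi(h)>w$. In that case, locally uniformly in $h$,
\begin{equation}\label{pole2}
\cG(w,h)=\frac{C(h)e^{\Lambda(h)}}{\chi(h)-w}+O(1).
\end{equation}
Comparing the two ranges of convergence and using the continuity of $\chi$, we get
\begin{equation}\label{id1}
\chi(\Phi(w))=w .
\end{equation}
This holds for all $w<0$, so $\chi'(h_0)\Phi'(w)=1$. Therefore
\begin{equation}\label{eps}
\chi(h)-w\sim\frac{h_0-h}{-\Phi'(w)}\qquad(h\uparrow h_0),
\end{equation}
and \eqref{pole1} and \eqref{pole2} give
\begin{equation}\label{id2}
-\Phi'(w)\,C(\Phi(w))\,e^{\Lambda(\Phi(w))}=A(w).
\end{equation}

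Both sides of \eqref{id1} and of \eqref{id2} are real analytic on $\RR$. Hence these identities hold for every real $w$, and the second one shows that $\Phi'<0$. Clearly $\Phi(w)\to+\infty$ as $w\to-\infty$. As $w\to+\infty$, $\Phi(w)$ cannot have a finite limit, by \eqref{id1} and the continuity of $\chi$. So $\Phi$ is a bijection, and \eqref{id1} and \eqref{id2} are the announced formulas.
\end{proof}

\subsection{The whole spectrum}

We now close the path into a loop. This replaces the interval by a circle, on which the Fredholm determinant is an explicit product.

\begin{proof}[Proof of Theorem \ref{T2}]
\textbf{Step 1: the traces.} The operator $Q_1$ is Hilbert--Schmidt, so for $n\ge2$,
\[
\tr\,Q_1^n=\int q(f_1,f_2)\cdots q(f_{n-1},f_n)\,q(f_n,f_1)\prod_{i=1}^n\WW_h(df_i).
\]
Concatenate $f_1,\dots,f_n$ and use the notation of Lemma \ref{gen}. The integrand requires the $n$ bridges to stay in the alcove $\{x_1<\dots<x_n<x_1+L\}$. By the reflection principle for the affine symmetric group \cite{GZ,HW}, Brownian motion killed on leaving this alcove has at time $1$ the transition density
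\[
\sum_{\sigma\in\mathfrak S_n}\mathrm{sgn}(\sigma)\sum_{k\in\ZZ^n,\ \sum k_i=0}\ \prod_{i=1}^np(x'_{\sigma(i)}+k_iL-x_i).
\]
In our case $x=(y_0,\dots,y_{n-1})$ and $x'=(y_1,\dots,y_{n-1},y_0+L)$. For $|\alpha|=1$, put
\[
\bar p_\alpha(a,b)=\sum_{k\in\ZZ}\alpha^kp(b-a+kL),
\]
and let $[\alpha]$ denote the coefficient of $\alpha^1$. After a cyclic permutation of $x'$, the density above becomes
\[
(-1)^{n-1}[\alpha]\det[\bar p_\alpha(x_i,x_j)]_{1\le i,j\le n}.
\]
This determinant is symmetric, $L$-periodic in each $x_i$, and invariant under a common translation. Its integral over $0=x_1<x_2<\dots<x_n<L$ is therefore $1/((n-1)!\,L)$ times its integral over $[0,L]^n$. We obtain
\begin{equation}\label{trace}
\frac{\tr\,Q_1^n}n=e^{-nh^2/2}\int_0^\infty e^{hL}b_n(L)\frac{dL}L,\qquad b_n(L):=\frac{(-1)^{n-1}}{n!}[\alpha]\int_{[0,L]^n}\det[\bar p_\alpha(x_i,x_j)]\,dx .
\end{equation}
The killed density lies between $0$ and the free one, which is at most $1$. Hence $0\le b_n(L)\le L^n/n!$. The same bound holds for $b_1(L)=Lp(L)$.

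\smallskip
\textbf{Step 2: a product formula.} Let $\Re w<0$ and $z=e^w$, and view $\bar p_\alpha$ as an operator on $L^2(0,L)$. Its norm is at most $1$, and its $n$-th power has trace $L\sum_k\alpha^kp_n(kL)$.

For $x>0$, the first-passage density $t\mapsto xp_t(x)/t$ has Laplace transform $\lambda\mapsto e^{-x\sqrt{2\lambda}}$. The function $e^{tw}xp_t(x)t^{-1}\un_{t>0}$ belongs to the Schwartz class, so Poisson summation gives
\[
\sum_{n\ge1}\frac{z^n}n\,x\,p_n(x)=\sum_{m\in\ZZ}e^{-x\xi_m(w)} .
\]
Consequently
\[
\ln\det(I-z\bar p_\alpha)=-L\ell(w)-\sum_{k\ge1}\frac{\alpha^k+\alpha^{-k}}k\sum_{m\in\ZZ}e^{-kL\xi_m(w)},
\]
that is,
\[
\det(I-z\bar p_\alpha)=e^{-L\ell(w)}\prod_{m\in\ZZ}\big(1-\alpha e^{-L\xi_m(w)}\big)\big(1-\alpha^{-1}e^{-L\xi_m(w)}\big).
\]
Expand the left-hand side as a Fredholm series and take the coefficient of $\alpha$. This yields
\begin{equation}\label{sumIJ}
\sum_{n\ge1}z^nb_n(L)=\sum_{|I|=|J|+1}e^{-L\Phi_{I,J}(w)} .
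\end{equation}

\smallskip
\textbf{Step 3: the zeros.} The regularized determinant $\det_2(I-\theta Q_1)$ is entire in $\theta$, and its zeros are the inverses of the nonzero eigenvalues of $Q_1$. For small $\theta$ it equals $\exp(-\sum_{n\ge2}\theta^n\tr\,Q_1^n/n)$; see \cite[Chapter 9]{Si}.

For $\Re u>0$, let $\cE(u)=\exp(-\int_1^\infty e^{-Lu}dL/L)$. The exponential integral differs from $-\ln u$ by an entire function. So $\cE$ extends to an entire function whose only zero is $u=0$. Moreover $|\cE(u)-1|\le2e^{-\Re u}$ when $\Re u\ge1$.

Take $0<\Im w<2\pi$ with $\Re w$ very negative. Since $\Re\xi_m\ge\sqrt{-2\Re w}$, we then have $\Re\Phi_{I,J}(w)\ge h+1$ for all $(I,J)$. Split the integral in \eqref{trace} at $L=1$. By the bound on $b_n$, the part $L\le1$ sums to an entire function of $z$. For the part $L>1$ we use \eqref{sumIJ}, whose term $n=1$ only adds a multiple of $z$. We get, with an entire function $H$,
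\begin{equation}\label{prod}
{\det}_2\big(I-e^{w+h^2/2}Q_1\big)=e^{H(e^w)}\prod_{|I|=|J|+1}\cE\big(\Phi_{I,J}(w)-h\big).
\end{equation}
Now $\Re\xi_m\sim\sqrt{2\pi|m|}$ as $|m|\to\infty$, locally uniformly in $w$, and
\[
\sum_{I,J}e^{-\Re\Phi_{I,J}}\le e^{-\Re\ell}\prod_m\big(1+e^{-\Re\xi_m}\big)^2 .
\]
Hence the product in \eqref{prod} converges absolutely and locally uniformly on $0\le\Im w<2\pi$. The identity extends to the open strip by analyticity, and to the real axis by continuity. Such a product vanishes exactly when one of its factors does.
\end{proof}

\section{The shape of a long bubble}\label{long}

Let $\Psi$ be a bounded function of $j$ consecutive windows. Let $M_\Psi$ be the operator whose kernel with respect to $\WW_h$ is
\[
(f_0,f_{j+1})\longmapsto\int q(f_0,f_1)\cdots q(f_j,f_{j+1})\,\Psi(f_1,\dots,f_j)\prod_{l=1}^j\WW_h(df_l).
\]
Then $\EE_f[\Psi(Z_m,\dots,Z_{m+j-1})\un_{\tau>n}]=Q_{m-1}M_\Psi Q_{n-m-j}\un(f)$. Dividing by $Q_n\un(f)$ and using Proposition \ref{qsd}, we see that the limit $\PP^*$ exists, does not depend on $f$, and is given by
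\begin{equation}\label{star}
\EE^*[\Psi]=e^{(j+1)\Lambda}\,\nu(M_\Psi\varphi).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose first that $w<0$, and let $h_0=\Phi(w)$. For $h<h_0$, consider
\[
\cG_g=\sum_{n\ge1}e^{n(w+h^2/2)}\,\EE_{\WW_h}\Big[\un_{\tau>n-1}\sum_{0<i_0<\dots<i_k<n}g(W_{i_1}-W_{i_0},\dots,W_{i_k}-W_{i_0})\Big].
\]
We compute its double pole at $h_0$ in two ways.

\smallskip
\textbf{Step 1: by Fredholm minors.} For $X=(a,a+x_1,\dots,a+x_k)$ with all entries in $(0,L)$, put
\[
\varrho_L(X)=(-1)^{k+1}\Delta_LR_L\binom{0,\,X}{L,\,X}=(-1)^{k+1}\Delta_Le^{-\xi L}\,U_L\binom{0,\,X}{L,\,X},
\]
and put $\varrho_L(X)=0$ otherwise. By \eqref{shepp} and \eqref{minor},
\[
\cG_g=\int_0^\infty e^{hL}\int_0^L\int g(x)\,\varrho_L(X)\,dx\,da\,dL .
\]
By Lemmas \ref{kac}--\ref{amp}, $e^{h_0L}\varrho_L$ is bounded. When $a\to\infty$ and $L-a\to\infty$, taking the Schur complement of the first entry shows that it tends to
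\[
A(w)\det\big[1/\xi-U(x_j-x_i)\big]_{0\le i,j\le k}.
\]
In \eqref{kernel}, move $\Gamma$ down to the real axis. In between we have $|\Im(s^2/2)|<\pi$, so the only pole crossed is $s=i\xi$. Thus
\[
\cK(x)=\frac{e^{-\xi x}}\xi-\sum_{n\ge1}z^np_n(x)=e^{-\xi x}\Big(\frac1\xi-U(x)\Big).
\]
The exponential factors cancel in the determinant. By dominated convergence,
\begin{equation}\label{dp1}
(h_0-h)^2\,\cG_g\longrightarrow A(w)\int g(x)\det[\cK(x_j-x_i)]\,dx\qquad(h\uparrow h_0).
\end{equation}

\smallskip
\textbf{Step 2: by the transfer operator.} With $y_i=f_1(1)+\dots+f_i(1)$, let
\[
\Psi_j=\sum_{0<i_1<\dots<i_k=j}g(y_{i_1},\dots,y_{i_k}),\qquad M_j=M_{\Psi_j}.
\]
Only positive increments $f_l(1)$ with a bounded sum contribute to $M_j$, and $\Psi_j$ has at most $2^j$ terms. So the kernel of $M_j$ is bounded by $c_1^j/j!$. It is entire in $h$, and the bound is locally uniform for complex $h$. With $\theta=e^{w+h^2/2}$,
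\[
\cG_g=\sum_{j\ge k}\ \sum_{i,i'\ge1}\theta^{\,i+j+i'}\int_DQ_1^{i-1}M_jQ_1^{i'-1}\un\;d\WW_h .
\]
We have $\theta e^{-\Lambda(h)}=e^{-(\chi(h)-w)}$. Lemma \ref{pert} and \eqref{star} therefore give, as $h\uparrow h_0$,
\[
(\chi(h)-w)^2\,\cG_g\longrightarrow C\sum_je^{(j+2)\Lambda}\nu(M_j\varphi)=Ce^\Lambda\sum_j\EE^*[\Psi_j],
\]
where the limit is evaluated at $h_0$. Comparing with \eqref{dp1}, and using \eqref{eps} and \eqref{id2}, we obtain
\[
|\Phi'(w)|\sum_j\EE^*[\Psi_j]=\int g(x)\det[\cK(x_j-x_i)]\,dx .
\]
This is the theorem for $w<0$.

\smallskip
\textbf{Step 3: continuation.} The number $\nu(M_j\varphi)$ is the trace of the product of $M_j$ with the principal eigenprojection. By Lemma \ref{pert} and the bound on $M_j$, the sum $\sum_j\EE^*[\Psi_j]$ is thus real analytic in $h$. The kernel \eqref{kernel} is real analytic in $w$, locally uniformly in $x$. Indeed, on a fixed contour $\Gamma$ the denominator stays away from $0$ and grows like $e^{(\Re s)^2/2}$. The identity therefore extends to every real $w$.
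\end{proof}

\begin{rem}
By continuation from $w<0$, we have $\cK(0)=|\Phi'(w)|$. Inclusion--exclusion in Theorem \ref{T3} then gives the law of the price increase over one window:
\[
\PP^*[W_1>x]=-\frac1{|\Phi'(w)|}\,\frac d{dx}\det(I-\cK)_{L^2(0,x)},
\]
where $\cK$ acts by convolution.
\end{rem}

\section{Scan statistics}\label{scan}

For a lattice walk the Fredholm minor is itself a Toeplitz determinant. We use the strong Szeg\H o theorem \cite[Chapter 5]{BS} in the following form. If $\ln a(u)=\sum_{n\in\ZZ}c_nu^n$ is holomorphic near a circle centred at $0$, then the $L\times L$ Toeplitz determinant with symbol $a$ is equivalent to $\exp(Lc_0+\sum_{n\ge1}nc_nc_{-n})$ as $L\to\infty$.

\begin{proof}[Proof of Theorem \ref{T4}]
By Remark \ref{poisson} in the appendix,
\[
F_{k,\mu}(T)=C(\mu)e^{-\Lambda(\mu)T}\big(1+O(e^{-\delta T})\big),
\]
with $\Lambda$ and $C$ real analytic on $(0,\infty)$, and the estimate at integer times is locally uniform in $\mu$.

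\smallskip
\textbf{Step 1: a Toeplitz determinant.} The event defining $F_{k,\mu}(n-1)$ says that the integers $y_i=iK-N_i$, $0\le i\le n$, increase, and that the paths $(iK-N_{i-1+s})_{s\in[0,1]}$, $1\le i\le n$, stay strictly ordered. The $i$-th path goes from $y_{i-1}+K$ to $y_i$ by unit jumps. So the Karlin--McGregor theorem applies. With $\mathsf p$ the law of $K-N_1$, it gives
\[
F_{k,\mu}(n-1)=\sum_{0=y_0<y_1<\dots<y_n}\det[\mathsf p(y_j-y_{i-1})]_{1\le i,j\le n},
\]
and all the terms are nonnegative.

Let $\mathsf D_L$ be the determinant of the matrix $z\mathsf p(y-x)-\un_{x=y}$, with rows $x=0,\dots,L-1$ and columns $y=1,\dots,L$. Expand it according to the set of entries where $-1$ is chosen. These entries lie just below the diagonal, so each sign $-1$ is cancelled by the cofactor sign. For $z>0$ we get
\begin{equation}\label{toep}
\sum_{n\ge1}z^nF_{k,\mu}(n-1)=\sum_{L\ge1}\mathsf D_L .
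\end{equation}
The determinant $\mathsf D_L$ is Toeplitz, with symbol $\alpha^{-1}(z\alpha^Ke^{\mu/\alpha-\mu}-1)$. Take $z=e^\mu(Kv/\mu)^K$ and substitute $\alpha=\mu/(Ku)$. This substitution only transposes the matrix and conjugates it by a diagonal one. Hence $\mu^L\mathsf D_L$ is the Toeplitz determinant with symbol
\[
a(u)=Ku\Big(\frac{v^K}{(ue^{-u})^K}-1\Big),
\]
which does not depend on $\mu$.

\smallskip
\textbf{Step 2: its asymptotics.} Let $0<v<1/e$. The map $u\mapsto ue^{-u}$ is injective on the unit disc. So the zeros of $a$ in this disc are $u_0=\mathcal T(v)$ and $u_1,\dots,u_k$. Since $\mathcal T$ has positive coefficients, $|u_j|<u_0$ for $j\ge1$. Near $0$ we have $a(u)\sim Kv^Ku^{-k}$, and $\prod_{j=1}^k(-u_j)=v^ke^V$. Therefore
\[
a(u)=\mu_0\,b(u)\prod_{j=1}^k(1-u_j/u),\qquad\mu_0:=Kve^{-V},
\]
where $b$ is holomorphic and zero-free for $|u|<u_0$, and $b(0)=1$. Apply Szeg\H o's theorem on a circle of radius slightly less than $u_0$. As $c_{-n}=-\sum_ju_j^n/n$, it gives
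\[
\mathsf D_L\sim E\,(\mu_0/\mu)^L,\qquad E=\prod_{j=1}^k\frac1{b(u_j)} .
\]
Differentiating the two expressions of $a$ at $u_j$, we find
\[
-K^2u_j(1-u_j)=\mu_0\,b(u_j)\prod_{l\ne j}(1-u_l/u_j),\qquad\text{so}\qquad E=\frac{e^{-KV}\prod_{j\ne l}(1-u_l/u_j)}{K^k\prod_j(1-u_j)} .
\]

\smallskip
\textbf{Step 3: identification.} Keep $v$ fixed and vary $\mu$. The series \eqref{toep} converges exactly when $\mu>\mu_0$, and it is equivalent to $E/\ln(\mu/\mu_0)$ as $\mu\downarrow\mu_0$. On the other hand, put $\chi(\mu)=\Lambda(\mu)-\mu+K\ln\mu$. The series converges exactly when $\chi(\mu)>K\ln(Kv)$, and it then equals $Ce^\Lambda/(\chi(\mu)-K\ln(Kv))+O(1)$. As in Section \ref{rate}, we deduce
\[
\chi(\mu_0)=K\ln(Kv),\qquad C(\mu_0)e^{\Lambda(\mu_0)}\,\frac{d\ln\mu_0}{d\ln v}=KE .
\]
Here
\[
\frac{d\ln\mu_0}{d\ln v}=1-\sum_j\frac{u_j}{1-u_j}=K-\sum_j\frac1{1-u_j}.
\]
The $u_j$ are analytic in $v\in(0,\infty)$ and never equal $0$ or $1$, so both identities hold for all $v>0$. The first one shows that $\mu_0$ has a nonvanishing derivative. It also shows that $\mu_0$ has no finite positive limit as $v\to\infty$. Since $\mu_0\sim Kv$ at $0$, the map $v\mapsto\mu_0$ is an increasing bijection of $(0,\infty)$. Finally, the first identity reads $\Lambda(\mu_0)=\mu_0+KV$, and the second gives the constant.
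\end{proof}

\section{Numerical considerations}\label{num}

The values in this section play no role in the proofs. At level zero, Slepian's inequality gives $\Lambda(0)\le-\ln F_0(1)<2\pi$, so the series \eqref{zeta} can be used. We find
\[
\Lambda(0)\approx1.5972,\qquad C(0)\approx0.4427 .
\]
The first number agrees with the approximation in \cite{NZ}. For $T=1$ and $T=2$ the integrals \eqref{shepp} are elementary, and the asymptotic formula is already close:
\[
\begin{array}{c|c|c}
T&F_0(T)&C(0)e^{-\Lambda(0)T}\\ \hline
1&\frac14-\frac1{2\pi}\approx0.0908&0.0896\\[2pt]
2&\frac16-\frac{2+\sqrt3}{8\pi}\approx0.01817&0.01815
\end{array}
\]

The two extreme regimes can be read from \eqref{Phi}. When $h\to+\infty$ the buying pressure dominates the noise, and $\Lambda(h)\sim h\,p(h)$, as expected from extreme value theory. When $h\to-\infty$ the required slope is far above the drift, and
\[
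\Lambda(h)-\frac{h^2}2\sim\Big(\frac{3\pi|h|}{2\sqrt2}\Big)^{2/3}.
\]

For $k=1$, Theorem \ref{T4} gives $F_{1,\mu}(T)\sim\frac{e^x}{1+x}e^{-(\mu-x)(T+1)}$ with $xe^x=\mu$. This is the classical result for hard rods.

\section{Conclusion}

With a single window, the state of the market is a whole piece of trajectory, and one might expect the persistence problem to be harder than in finite dimension. It turns out to be solvable, because the survival of the trend is an ordering constraint between successive pieces of one path. The rate, the constant, the spectrum and the conditioned price all follow from this fact.

The same fact limits the method. It does not apply to the linear feedback of \cite{GMP}, to mixtures of windows, or to a two-sided barrier on the slope. In those cases the pieces either interact or are constrained by more than their order.

\appendix
\section{On the quasi-stationary distribution}

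We use Jentzsch's theorem \cite[Theorem V.6.6]{Sc}. If a compact operator on $L^2$ has an almost everywhere positive kernel, then its spectral radius is a positive simple eigenvalue, the corresponding left and right eigenfunctions are almost everywhere positive, and the rest of the spectrum lies in a smaller disc.

\begin{proof}[Proof of Proposition \ref{qsd}]
By Jensen's inequality and the invariance of $\WW_h$, each $Q_t$ is a contraction of $L^2(D,\WW_h)$. By \eqref{q}, $Q_1$ is Hilbert--Schmidt, and
\begin{equation}\label{sup}
\sup_D|Q_1g|\le\|g\|_2 .
\end{equation}

Let $f_1,f_2\in D$ and $f(s)=Ms$. For $M$ large, $q(f_1,f)=q(f,f_2)=1$. This remains true in a uniform neighbourhood of $f$, which has positive measure. So the kernel of $Q_2$ is positive everywhere on $D\times D$.

Jentzsch's theorem provides $\Lambda$, a positive eigenfunction $\varphi$, and a probability $\nu$ with a density in $L^2$, such that $\nu(\varphi)=1$ and
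\[
\big\|e^{2n\Lambda}Q_{2n}g-\nu(g)\varphi\big\|_2\le c_1e^{-2\delta n}\|g\|_2 .
\]
Each $Q_t$ commutes with $Q_2$, so it multiplies $\varphi$ and $\nu$ by a common scalar in $[0,1]$. This scalar is multiplicative in $t$, hence equal to $e^{-\Lambda t}$. The $L^2$ estimate therefore holds for all real times.

Choose the version $\varphi=e^\Lambda Q_1\varphi$. It is bounded by \eqref{sup}, and it is positive everywhere because it equals $e^{2\Lambda}Q_2\varphi$. For $t\ge1$, writing $Q_t=Q_1Q_{t-1}$ and using \eqref{sup} gives the uniform estimate. For $t\le1$ it is trivial.

Finally, for any probability $\nu'$ on $D$ we get $\nu'(Q_tg)/\nu'(Q_t\un)\to\nu(g)$. If $\nu'$ is quasi-stationary, the left-hand side is $\nu'(g)$, so $\nu'=\nu$.
\end{proof}

Let $\rho_h(f)=e^{hf(1)-h^2/2}$ be the density of $\WW_h$ with respect to $\WW_0$. Multiplication by $\rho_h^{1/2}$ is an isometry onto the fixed space $L^2(D,\WW_0)$. It turns $Q_1$ into the operator $\widetilde Q_h$ with kernel
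\[
\rho_h(f_1)^{1/2}\,q(f_1,f_2)\,\rho_h(f_2)^{1/2},
\]
and it turns $g\mapsto\nu(g)\varphi$ into a rank-one projection $\Pi_h$.

\begin{lem}\label{pert}
The functions $\Lambda(h)$, $\Pi_h$ and $C(h)$ are real analytic. Locally uniformly in $h$, we have $e^{n\Lambda(h)}\widetilde Q_h^n=\Pi_h+O(e^{-\delta n})$ in operator norm.
\end{lem}

\begin{proof}
The map $h\mapsto\rho_h^{1/2}$ is entire with values in $L^2(\WW_0)$. So $h\mapsto\widetilde Q_h$ is entire with values in the Hilbert--Schmidt operators. For real $h$, the eigenvalue $e^{-\Lambda(h)}$ is simple, and the rest of the spectrum lies inside a smaller circle.

By analytic perturbation theory \cite[Chapter VII]{Ka}, this situation persists for nearby $h$. The eigenvalue and its projection are holomorphic there, and the resolvent stays bounded on the circle. Cauchy's formula on this circle gives the uniform estimate. Finally, $F_h(n)=\int_D\rho_h^{1/2}\,\widetilde Q_h^n\rho_h^{1/2}\,d\WW_0$, so $C(h)=\int_D\rho_h^{1/2}\,\Pi_h\rho_h^{1/2}\,d\WW_0$.
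\end{proof}

\begin{rem}\label{poisson}
Both proofs apply to the Poisson process. Take for $D$ the set of configurations with at most $k$ points in $(0,1]$, and replace $\WW_h$ by the Poisson law of intensity $\mu$. The kernel $q(f_1,f_2)$ is the indicator that no unit window of the concatenation contains more than $k$ points. The kernel of $Q_2$ is positive because the middle window may be empty. The density with respect to intensity $1$ is $e^{1-\mu}\mu^{\#f}$, whose square root is holomorphic for $\Re\mu>0$.
\end{rem}

\end{document}
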